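\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\N{\mathcal N}\def\eps{\varepsilon}
\def\uc{\operatorname{UC}}\def\im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}
\title[Universality of abominable properties]{On the universality of abominable spectral properties for analytic one-frequency Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Avila, Last, Shamis and Zhou showed that the almost Mathieu operator with a well approximated frequency can be as irregular as any one-dimensional Schr\"odinger operator. We prove that the same is true for \emph{every} non-constant real-analytic potential. Any given improvement of the log-H\"older bound on the integrated density of states fails for generic frequencies, and so does any given modulus of continuity for the Lyapunov exponent. Generically, the spectrum also fails the Parreau--Widom condition. At gap edges we give explicit arithmetic conditions for such behaviour, and we prove a converse. In particular, for the almost Mathieu operator with $|\log\lambda|<2\beta(\alpha)$, the critical log-H\"older exponent of the integrated density of states is exactly $2\beta/(2\beta-|\log\lambda|)$, and that of the Lyapunov exponent is smaller by one.
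\end{abstract}
\maketitle

\section{Introduction}

Let $v$ be a real-analytic function on $\T=\R/\Z$. We study the operators
\begin{equation}\label{op}
(H_{\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+v(\theta+n\alpha)\psi(n)
\end{equation}
on $\ell^2(\Z)$. The choice $v(\theta)=2\lambda\cos2\pi\theta$, $\lambda>0$, gives the almost Mathieu operator. Put $S(\alpha)=\bigcup_\theta\sigma(H_{\alpha,\theta})$. For irrational $\alpha$, let $\rho$ be the density of states measure, $\N$ its distribution function, and $\gamma$ the Lyapunov exponent. They are linked by the Thouless formula
\begin{equation}\label{thouless}
\gamma(E)=\int\log|E-E'|\,d\rho(E').
\end{equation}

Two regularity statements hold for all irrational frequencies: $\N$ is log-H\"older continuous (Craig--Simon \cite{CS}), and $\gamma$ is continuous (Bourgain--Jitomirskaya \cite{BJ}). Finer properties depend on
\[
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\log q_{n+1}}{q_n},
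\]
where $p_n/q_n$ are the convergents of $\alpha$.

Avila, Last, Shamis and Zhou \cite{ALSZ} discovered that the almost Mathieu operator with Liouville frequencies saturates the Craig--Simon bound, and that its spectrum need not satisfy the Parreau--Widom condition. Their proof uses self-duality, Chambers' formula and the gap structure of that model. In \cite[Section 1.5]{ALSZ} they raise the problem of other potentials, and suggest that $e^\gamma$ should replace $\lambda$ in the supercritical regime.

We show that these phenomena occur for all non-constant analytic potentials, and we confirm the suggested role of $e^\gamma$. We also find the exact exponents, which are new even for the almost Mathieu operator.

\subsection{Arbitrary analytic potentials}
A gauge is a non-decreasing function $\omega:(0,1]\to(0,\infty)$ with $\omega(+0)=0$. We write $f\in\uc[\omega]$ if $|f(E)-f(E')|\le C\omega(|E-E'|)$ for $0<|E-E'|\le1$. Put $\omega_t(s)=\log^{-t}(e/s)$, so that the Craig--Simon theorem reads $\N\in\uc[\omega_1]$.

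A compact set $S\subset\R$ is \emph{homogeneous} if $|S\cap(E-s,E+s)|\ge cs$ for some $c>0$, all $E\in S$ and all $0<s\le1$. It satisfies the \emph{Parreau--Widom condition} if
\begin{equation}\label{pw}
V(S):=\sum_{J}\sup_J g<\infty .
\end{equation}
Here $g$ is the Green function of $\C\setminus S$ with pole at infinity, and $J$ runs over the bounded gaps. Homogeneity implies \eqref{pw}, see \cite{JM}. These conditions underlie the inverse spectral theory of Sodin and Yuditskii \cite{SY}.

\begin{theorem}\label{A}
Let $v$ be any non-constant real-analytic function. Let $\omega$ be a gauge with $\omega(s)\log\frac1s\to0$ as $s\to0$, and let $\widetilde\omega$ be an arbitrary gauge. For a dense $G_\delta$ set of $\alpha$,
\begin{enumerate}
\item $\N\notin\uc[\omega]$;
\item $\gamma\notin\uc[\widetilde\omega]$;
\item $S(\alpha)$ fails the Parreau--Widom condition, and so is not homogeneous.
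\end{enumerate}
\end{theorem}

Thus neither the Craig--Simon theorem nor the continuity theorem of Bourgain and Jitomirskaya can be improved for even one non-constant analytic potential. For the almost Mathieu operator, (1) and (3) are due to \cite{ALSZ}, where (2) is proved for $\widetilde\omega=\omega_t$ with $t>2$.

The picture for Diophantine and weakly Liouville frequencies is the opposite one. H\"older continuity in the regime $\gamma>0$ was proved by Goldstein and Schlag \cite{GS1}, and extended to more frequencies in \cite{YZ,HZ,HS2}. See \cite{HS1,YY} for the best H\"older exponent, and \cite{DGSV,LYZZ} for homogeneity.

\subsection{Explicit frequencies}
Let $v$ be holomorphic for $|\im\theta|<h_v\le\infty$. Put
\[
A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad A_n(\theta)=A(\theta+n\alpha)\cdots A(\theta+\alpha),
\]
and $\gamma(E,y)=\lim_n\frac1n\int_\T\log\|A_n(x+iy)\|\,dx$. For real $E$, the function $\gamma(E,\cdot)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$ (Avila \cite{Av}). For $E\in S(\alpha)$, write its first non-horizontal piece in $y\ge0$ as
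\begin{equation}\label{ell}
\gamma(E,y)=2\pi\kappa y+b_0\quad(y_0\le y\le y_1),\qquad\text{and set}\quad\ell(E)=|b_0|.
\end{equation}
If there is no such piece, set $\ell(E)=\infty$.

At supercritical and critical energies $y_0=0$, $\kappa$ is Avila's acceleration, and $\ell(E)=\gamma(E)$. At subcritical energies $\ell(E)=2\pi\kappa y_0$. For non-constant trigonometric polynomials $\ell$ is finite. For the almost Mathieu operator $\kappa=1$ and $\ell=|\log\lambda|$ on the whole spectrum \cite{Av}.

A \emph{gap edge} is an endpoint of a bounded or unbounded component of $\R\setminus S(\alpha)$.

\begin{theorem}\label{B}
Let $E_0$ be a gap edge with $\ell=\ell(E_0)<2\beta$. Put
\[
t_*=\frac{2\beta}{2\beta-\ell}\qquad(t_*=1\text{ if }\beta=\infty).
\]
\begin{enumerate}
\item For every $t>t_*$,
\[
\limsup_{E\to E_0}\frac{|\N(E)-\N(E_0)|}{\omega_t(|E-E_0|)}=
\limsup_{E\to E_0}\frac{|\gamma(E)-\gamma(E_0)|}{\omega_{t-1}(|E-E_0|)}=\infty .
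\]
\item The lower Lebesgue density of $S(\alpha)$ at $E_0$ is zero.
\item If $\ell<\beta/3$, then $S(\alpha)$ fails the Parreau--Widom condition.
\end{enumerate}
\end{theorem}

\subsection{Sharpness of the exponents}
Han and Schlag \cite{HS2} proved H\"older continuity when $\gamma(E)>4\kappa\beta$. The next theorem improves on the Craig--Simon bound for every finite $\beta$.

\begin{theorem}\label{C}
Let $\beta<\infty$, and let $E_0\in S(\alpha)$ have $L=\gamma(E_0)>0$ and acceleration $\kappa$. If $t>1$ and
\[
(t-1)\beta<\frac{tL}{2\kappa},
\]
then $\N\in\uc[\omega_t]$ and $\gamma\in\uc[\omega_{t-1}]$ on a neighbourhood of $E_0$.
\end{theorem}

For $\kappa=1$ and $L<2\beta$ the condition is $t<t_*$. So Theorem~\ref{B}(1) is sharp at every supercritical gap edge of acceleration one.

\begin{corollary}\label{amo}
Consider the almost Mathieu operator with $|\log\lambda|<2\beta$, and let $t_*=2\beta/(2\beta-|\log\lambda|)$. For $t>0$:
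\begin{enumerate}
\item $\N\in\uc[\omega_t]$ if $t<t_*$, and $\N\notin\uc[\omega_t]$ if $t>t_*$;
\item $\gamma\in\uc[\omega_t]$ if $t<t_*-1$, and $\gamma\notin\uc[\omega_t]$ if $t>t_*-1$.
\end{enumerate}
\end{corollary}

For comparison, \cite{ALSZ} treats $|\log\lambda|<\frac23\beta$, and excludes $t>3$ for $\N$ and $t>4$ for $\gamma$ (respectively $t>2$ and $t>3$ if $|\log\lambda|<\frac12\beta$).

We do not decide the endpoint $t=t_*$, and for $\kappa\ge2$ there is a gap between Theorems~\ref{B} and~\ref{C}. The constant $\frac13$ in Theorem~\ref{B}(3) is the one obtained in \cite{ALSZ} for the almost Mathieu operator; we do not claim that it is optimal.

\subsection{Structure of the paper, and a barrier in momentum}
Let $p/q$, $p'/q'$ be consecutive convergents, let $\eta=q\alpha-p$, and let $T=e^{iK}$ be the shift by $q$ sites. Then $T$ conjugates the phase $\theta$ to $\theta+\eta$. If a vector avoids an arc in the spectrum of $T$, the fractional powers $T^s$ act on it almost locally and conjugate $\theta$ to $\theta+s\eta$, up to exponentially small errors. A single localized approximate eigenvector of this kind therefore produces one for \emph{every} phase, at the same energy. This puts mass about $1/q'$ into a tiny interval (Section~\ref{s:aux}).

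Such vectors need two barriers, one in space and one in the quasi-momentum $K$. The second comes from a general inequality (Lemma~\ref{pin}): \emph{at a gap edge, states with $K$ near $\pi/2$ cost energy at least $c/(q^2\mathcal P)$, where $\mathcal P$ bounds the Dirichlet determinants of size $q-1$.} This inequality replaces Chambers' formula and duality.

The main estimate is proved in Section~\ref{s:main}. Theorems~\ref{B}, \ref{A} and~\ref{C} are proved in Sections~\ref{s:B}, \ref{s:A} and~\ref{s:C}.

That closed semiclassical orbits give exponentially narrow bands is familiar from the work of Helffer--Sj\"ostrand \cite{HeS} and Fedotov--Klopp \cite{FK}. The difficulty here is that the period grows and no non-degeneracy is available. Our weighted estimate is of Agmon type \cite{Ag}, and counting zeros through the acceleration in Section~\ref{s:C} follows Han and Schlag \cite{HS1,HS2}.

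\section{Auxiliary statements}\label{s:aux}

\subsection{Preliminaries}
We omit $\alpha$ from the notation when it is fixed, and write $A_n^E$ when the energy matters. The letters $c,C$ denote positive constants which may change from line to line. We use the following known facts; see \cite{DF} for background.

\smallskip
(F1) The phase-averaged Lyapunov exponent is jointly continuous in $(\alpha,E)$ at irrational $\alpha$ \cite{BJ}. For irrational $\alpha$, any $E_0,y$ and any $\eps>0$, we have $\sup_x\|A_n(x+iy)\|\le C_\eps e^{n(\gamma(E_0,y)+\eps)}$ for all $n$, and this bound persists for nearby energies, heights and frequencies (\cite{Fu} and subadditivity).

(F2) The cocycle is uniformly hyperbolic at height $y$ if and only if no phase on that line admits a non-zero bounded solution. At height $0$ this happens if and only if $E\notin S(\alpha)$. If $\gamma(E,y)>0$, it happens if and only if $\gamma(E,\cdot)$ is affine near $y$ \cite{Av}. In the uniformly hyperbolic region the invariant directions are holomorphic, and $\gamma(\cdot,y)$ is harmonic.

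(F3) The Hausdorff distance between $S(\alpha)$ and $S(\alpha')$ is at most $C|\alpha-\alpha'|^{1/2}$ \cite{AMS}.

(F4) We have $\frac1{2q'}<|\eta|<\frac1{q'}$. Any $q'$ consecutive points of an orbit of the rotation meet every arc of length $2|\eta|$. Any $q$ consecutive points are $\frac1{2q}$-separated. The sum of a function $\varphi$ over $q'$ consecutive points differs from $q'\int\varphi$ by at most $\operatorname{Var}\varphi$ (Denjoy--Koksma).
\smallskip

For a non-zero solution $\psi$ of $H_\theta\psi=E\psi$, put $\Psi(n)=(\psi(n+1),\psi(n))^{\mathsf T}$ and $r_n=\|\Psi(n)\|$. Then
\begin{equation}\label{tri}
\|A_{n-m}(\theta+m\alpha)\|\le C\,r_mr_n\sum_{j=m}^n r_j^{-2}\qquad(m<n).
\end{equation}
Indeed, in orthonormal frames with first vector $\Psi(j)/r_j$, the one-step matrices are triangular. Their diagonal entries are $(r_{j+1}/r_j)^{\pm1}$ and their corner entries are bounded. Multiplying them gives \eqref{tri}.

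We also note a consequence of \eqref{thouless}: for real $E$ and $0<s<1$,
\begin{equation}\label{mass}
\gamma(E+i\sqrt s)-\gamma(E)\ge\tfrac12\,\rho[E-s,E+s]\,\log\tfrac1s .
\end{equation}

\subsection{Moving the phase}
Let $(T\psi)(n)=\psi(n+q)$ and write $T=e^{iK}$. All functions of $K$ below are $2\pi$-periodic. Let $Q$ and $Q_0$ be the spectral projections of $K$ onto the arcs $|k-\frac\pi2|\le\frac\pi4$ and $|k-\frac\pi2|\le\frac\pi8$. If an operator $X$ satisfies $TXT^{-1}=e^{2\pi ij\eta}X$, then
\begin{equation}\label{comm}
f(K)X=Xf(K+2\pi j\eta).
\end{equation}

\begin{proposition}\label{slide}
There are $c,\tau_0>0$, depending only on $v$, with the following property. Let $\tau_0\le\tau\le q'/q$ and $N\ge q'$. Suppose that a unit vector $\phi$, supported in an interval of length $N$, satisfies
\[
\|(H_\theta-E)\phi\|\le e^{-\tau},\qquad\|Q_0\phi\|\le e^{-\tau}
\]
for some real $\theta$ and $E$. Then
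\[
\rho[E-e^{-c\tau},E+e^{-c\tau}]\ge c/N,
\]
and $E$ lies within $e^{-c\tau}$ of an eigenvalue of the restriction of $H_0$ to $[1,10N]$.
\end{proposition}

\begin{proof}
Fix $s\in[-1,1]$. Let $f$ be the periodic extension of $e^{isk}$ from $(-\frac{3\pi}2,\frac\pi2)$. Let $\Gamma$ be the probability density on $[-\pi,\pi]$ proportional to $\cos^{2\lceil\tau\rceil}(k/2)$, and put
\[
m=\frac{f*\Gamma}{\int_{-\pi}^{\pi}e^{-isk}\Gamma(k)\,dk}.
\]
This is a trigonometric polynomial of degree at most $\lceil\tau\rceil$, with $|m|\le2$. At distance at least $\frac\pi{16}$ from the jump of $f$ we have $m=f+O(e^{-c\tau})$. Hence $\phi_s=m(K)\phi$ has norm at least $\frac12$, and it is supported in a fixed interval of length $5N$.

Let $X$ be multiplication by $e^{2\pi in\alpha}$. By \eqref{comm},
\[
H_{\theta+s\eta}\,m(K)-m(K)H_\theta=\sum_j\hat v_je^{2\pi ij\theta}X^j\Big(e^{2\pi ijs\eta}m(K)-m(K+2\pi j\eta)\Big).
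\]
If $|2\pi j\eta|\le\frac\pi{16}$, the bracket is $O(e^{-c\tau})$ on the range of $1-Q_0$. By analyticity of $v$, the other terms have total norm $O(e^{-cq'})$. Thus $\|(H_{\theta+s\eta}-E)\phi_s\|\le Ce^{-c\tau}$.

After a translation, we have approximate eigenvectors supported in $[2,7N]$ for all phases in an arc of length $2|\eta|$. By (F4), for \emph{every} phase there is a unit approximate eigenvector supported in $[2,8N]$, with error at most $e^{-c\tau}$. This gives the second assertion.

It follows also that each block of length $10N$ carries such a vector for $H_0$. Vectors from different blocks have disjoint supports, and so do their images under $H_0-E$. The min-max principle gives the first assertion.
\end{proof}

\section{The main estimate}\label{s:main}

In this section $E_0$ is a gap edge with $\ell=\ell(E_0)<2\beta$. Replacing $v$ by $-v$ if necessary, we assume that $(E_0,E_0+2d)\cap S=\varnothing$ for some $d>0$. Fix $a,b$ with
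\[
\ell/2<a<b<\beta .
\]
We let $q\to\infty$ along the denominators with $q'\ge e^{bq}$, and put
\begin{equation}\label{par}
\delta=e^{-2aq},\qquad\tau=q'\sqrt\delta\ge(q')^{1-a/b}.
\end{equation}
Constants do not depend on $q$. Note that $e^{c\tau}$ dominates every power of $q'$ and of $e^q$.

\begin{proposition}\label{main}
For large $q$,
\[
\big|S\cap[E_0-\delta,E_0]\big|\le e^{-c\tau},
\]
and every $E\in S\cap[E_0-\delta,E_0]$ satisfies $\rho[E-e^{-c\tau},E+e^{-c\tau}]\ge c/q'$.
\end{proposition}

Write $M=A_q$. Its lower left entry is
\[
P(\theta)=\det\big(E-H_\theta|_{[1,q-1]}\big).
\]

\subsection{The barrier in momentum}
The operator $R=R_\theta=(E_0+d-H_\theta)^{-1}$ turns the gap edge into the top of the spectrum: $R\le1/d$.

\begin{lemma}\label{pin}
Let $\mathcal P\ge1$ be an upper bound for $|P(\theta)|$ over $\theta\in\T$ and $E\in[E_0,E_0+1/q]$. For large $q$,
\[
QRQ\le\Big(\frac1d-\frac{c}{q^2\mathcal P}\Big)Q .
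\]
\end{lemma}

\begin{proof}
Write $Y=\sin K=(T-T^*)/2i=\sum_\Lambda Y_\Lambda$, where $\Lambda$ runs over the $q$ cosets of $q\Z$ and $Y_\Lambda$ acts on $\ell^2(\Lambda)$. Let $\eps=c_1/(q\mathcal P)$ with $c_1$ small. We claim that
\begin{equation}\label{nospec}
\sigma(H+\eps Y_\Lambda)\cap\big(E_0+\eps^2\mathcal P,\ E_0+\tfrac32d\big)=\varnothing .
\end{equation}

Choose $E\in(E_0+\frac12\eps^2\mathcal P,E_0+\eps^2\mathcal P)$ which is not an eigenvalue of any restriction of $H$ to a finite interval. Restrict all operators to a large box, and take the Schur complement onto $\Lambda$. For $H-E$ it is a real Jacobi matrix. Its off-diagonal entries $x$ are of the form $\pm1/P$, so $|x|\ge1/\mathcal P$. Adding $\eps Y_\Lambda$ changes them to $x\pm i\eps/2$, and
\[
0\le|x\pm i\eps/2|-|x|\le\eps^2\mathcal P/8 .
\]
The phases of the off-diagonal entries of a Hermitian Jacobi matrix can be changed at will by a diagonal unitary. So the Schur complement of $H+\eps Y_\Lambda-E$ is unitarily equivalent to that of $H+Z-E$, for a real symmetric $Z$ on $\Lambda$ with $\|Z\|\le\eps^2\mathcal P/4$.

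By Sylvester's law of inertia, $H+\eps Y_\Lambda$ and $H+Z$ have the same number of eigenvalues below $E$ in the box. This is at least the number of eigenvalues of $H$ below $E_0$. On the other hand, $H+\eps Y_\Lambda$ has no more eigenvalues below $E_0+\frac32d$ than $H$ has below $E_0+\frac74d$. Hence its eigenvalues in $(E,E_0+\frac32d)$ have density zero.

A point of $\sigma(H+\eps Y_\Lambda)$ in this interval would give a finitely supported approximate eigenvector. By almost periodicity under $q\Z$, such vectors would recur with positive density. This proves \eqref{nospec}.

By \eqref{nospec}, $(E_0+d-H-\eps Y_\Lambda)^{-1}\le1/d+C\eps^2\mathcal P$. The left-hand side is $R+\eps RY_\Lambda R+O(\eps^2)$. Averaging over $\Lambda$ gives
\[
R+\frac\eps qRYR\le\frac1d+C\eps^2\mathcal P .
\]
Let $\phi=Q\phi$ be a unit vector and $w=\langle\phi,(1/d-R)\phi\rangle$. Then $\|R\phi-\phi/d\|\le C\sqrt w$ and $\langle\phi,Y\phi\rangle\ge1/\sqrt2$. So either $w\ge c$, or $\langle R\phi,YR\phi\rangle\ge c$ and then $w\ge c\eps/q-C\eps^2\mathcal P$. For small $c_1$ the lemma follows.
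\end{proof}

\subsection{The barrier in space}

\begin{lemma}\label{barrier}
For large $q$ and every real $E$ with $|E-E_0|\le\delta$, there are $\theta\in\T$ and $n\le q'$ with $\|A_n^E(\theta)\|\ge e^\tau$.
\end{lemma}

\begin{proof}
If $\gamma(E_0)>0$, this follows from $\sup\|A^E_{q'}\|\ge e^{q'\gamma(E)}$ and (F1). Assume that $\gamma(E_0)=0$. Fix $\eps>0$ with $\ell+3\eps<2a$ and $10\eps<b-a$.

Put $D=\operatorname{tr}M$, and let $P_2(\theta)$ be the lower left entry of $M(\theta)M(\theta-\eta)$. A direct computation shows that every solution satisfies
\begin{equation}\label{three}
P(\theta-\eta)\psi(q)+P(\theta)\psi(-q)=P_2(\theta)\psi(0).
\end{equation}
The discriminant of this recurrence is
\[
F(\theta)=P_2(\theta)^2-4P(\theta)P(\theta-\eta).
\]
We shall find an interval on which $F$ is positive and not too small. In Steps 1--4 the energy is $E_0$, and we write $\gamma(y)=\gamma(E_0,y)$. The lower left entry of $M^2$ is $PD$, so (F1) and Cauchy's estimate give
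\begin{equation}\label{F}
F=P^2(D^2-4)+O\big(e^{q(4\gamma(y)-b+o(1))}\big).
\end{equation}

\emph{Step 1: $\sup_\T|P|\ge c$.}
Let $\Delta$ be the discriminant of $H_{p/q,0}$, and let $E'=E_0+C\sqrt{|\eta|}$. By (F3), $|\Delta|\ge2$ on $[E',E_0+d]$. There $(\log|\Delta|)''\le-cq$, because $\Delta$ has $q$ real zeros in a bounded interval. Also $\log|\Delta(E')|\le o(q)$ by (F1). Taylor's formula now gives $|\Delta'(E')|\ge cq$.

But $\Delta'$ is a sum of $q$ Dirichlet determinants of size $q-1$. By (F1) and telescoping, each differs from a value of $P$ by at most $\sqrt{|\eta|}\,e^{o(q)}$. The claim follows.

\emph{Step 2: $|F|\ge e^{-(\ell+\eps)q}$ and $|P|\ge e^{-\eps q}$ on a subset of $\T$ of measure at least $c$.}
Let $y_0,y_1,\kappa$ be as in \eqref{ell}. For $y_0<|y|<y_1$ the cocycle is uniformly hyperbolic, by (F2). Since $\eta\to0$, there $|D|$ is comparable to $\|M\|=e^{q(\gamma(y)+o(1))}$. So is $|P|$, except where an invariant direction equals $(1,0)^{\mathsf T}$. The exceptional set is discrete, since $A$ does not preserve this direction.

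We may argue along subsequences. So assume that $\frac1q\log|P|$, $\frac1q\log|D\mp2|$ and $\frac1q\log|F|$ converge in $L^1_{\rm loc}(|y|<y_1)$ to subharmonic functions $u_P$, $u_\pm$ and $u_F$. The convergence also holds in $L^1(\T)$. Indeed, the horizontal means are convex in $y$ and hence converge for every $y$, while the pointwise upper limits do not exceed the limit functions. The functions $u_P,u_\pm$ are at most $\gamma(y)$, with equality for $y_0<|y|<y_1$.

If $y_0=0$, then $u_P=\gamma$, and $u_F=4\gamma$ by \eqref{F}. Both vanish on $\T$, and we are done.

Let $y_0>0$. In the strip $|y|<y_0$ we have $u_P\le0$. Step 1, Hartogs' lemma and the maximum principle give $u_P=0$ there. Since $\max(u_+,u_-)\ge0$, one of $u_\pm$ also vanishes identically in this strip. Call the other one $u$. By \eqref{F},
\[
\max(u_F,-b)=\max(u,-b)\qquad(|y|<y_0).
\]
Let $u^*(y)$ and $u_F^*(y)$ be the maxima over horizontal lines. Both are convex. Since $u^*=\gamma$ on $(y_0,y_1)$, we have $u^*(y_0)=0$, and the left derivative there is at most $2\pi\kappa$. Moreover $u_F^*=u^*$ just to the left of $y_0$. By convexity,
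\[
u_F^*(0)\ge-2\pi\kappa y_0=-\ell .
\]
In a strip above $\T$, $u_F$ is majorized by the Poisson integral of its boundary values. Hence $u_F^*(0)$ is also its essential supremum on $\T$. This completes Step 2.

\emph{Step 3: normalization.}
By Jensen's formula, $F$ and $P$ have $O(q)$ zeros $z_i$ in a fixed strip. Near $\T$ their logarithmic derivatives are $O(q+\sum|\theta-z_i|^{-1})$. Choose a point $\theta_0$ of the set from Step 2 at distance at least $q^{-2}$ from these zeros. On the complex disc $|\theta-\theta_0|\le q^{-4}$,
\begin{equation}\label{const}
F=(1+o(1))F(\theta_0),\qquad P=(1+o(1))P(\theta_0).
\end{equation}
Put $\chi=|F(\theta_0)|/P(\theta_0)^2$. Our choice of $\eps$ gives
\begin{equation}\label{chi}
\min(\chi,1)\ge e^{\eps q}\delta,\qquad|\eta|\le e^{-10\eps q}\sqrt\delta .
\end{equation}

Let $\theta_m=\theta_0+m\eta$ and $P_m=P(\theta_m)$, for $0\le m\le m_0=\lfloor q^{-4}/(4|\eta|)\rfloor$. Substitute $\psi(mq)=(P_mP_{m-1})^{1/4}z_m$ in \eqref{three}. We obtain
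\begin{equation}\label{jac}
(Jz)_m:=W_mz_m-\zeta_mz_{m+1}-\zeta_{m-1}z_{m-1}=0,
\end{equation}
where
\begin{align*}
W_m&=\operatorname{sgn}(P_0)\frac{P_2(\theta_m)}{\sqrt{P_mP_{m-1}}},\qquad W_m^2-4=\frac{F(\theta_m)}{P_mP_{m-1}},\\
\zeta_m&=\Big(\frac{P_{m+1}P_{m-1}}{P_m^2}\Big)^{1/4}=1+O(q^8\eta^2).
\end{align*}
The last estimate follows from \eqref{const} and Cauchy's inequality.

\emph{Step 4: $F(\theta_0)>0$.}
Suppose not. Then $4-W_m^2=(1+o(1))\chi$, and Cauchy's inequality gives $|W_{m+1}-W_m|\le Cq^4\chi|\eta|$. Put $\mu=\chi e^{-2\eps q}$ and $m_1=\chi^{-1/2}e^{3\eps q}$. By \eqref{chi}, $m_1=o(m_0)$. Choose a real $k$ with
\[
\operatorname{sgn}(P_0)(W_1-2\cos k)=-\mu ;
\]
then $|\sin k|\le C\sqrt\chi$. Let $z_m=e^{ikm}\varphi(m/m_1)$, where $\varphi\ne0$ is a fixed smooth function supported in $(0,1)$. By \eqref{chi},
\[
\|\operatorname{sgn}(P_0)Jz+\mu z\|\le C\Big(\frac{\sqrt\chi}{m_1}+\frac1{m_1^2}+q^4\chi|\eta|m_1+q^8\eta^2\Big)\|z\|=o(\mu)\|z\| .
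\]

Define a finitely supported $\phi$ by $\phi(mq)=(P_mP_{m-1})^{1/4}z_m$, solving the eigenvalue equation between these sites. Then $\xi=(E_0-H_{\theta_0})\phi$ is supported on $q\Z$, and
\[
\xi(mq)=\operatorname{sgn}(P_0)(P_mP_{m-1})^{-1/4}(Jz)_m .
\]
Therefore
\[
\langle\phi,\xi\rangle=-(1+o(1))\mu\|z\|^2,\qquad\|\xi\|^2\le Ce^{\eps q}\mu^2\|z\|^2=o(\mu)\|z\|^2 .
\]
But the spectrum of $E_0-H$ avoids $(-2d,0)$, so $\langle\phi,\xi\rangle\ge-\|\xi\|^2/(2d)$. This is a contradiction.

\emph{Step 5: growth.}
Replacing $E_0$ by $E$ changes $F$ and $P$ on the disc by at most $\delta e^{o(q)}$. So \eqref{const} and the estimates of Step 3 persist. With $\chi_1=\min(\chi,1)$ we get $|W_m|\ge2+\chi_1/10$ and $\zeta_m=1+o(\chi_1)$.

By induction, the non-zero solution of \eqref{jac} with $z_1=0$ satisfies $|z_{m+1}|\ge(1+\sqrt{\chi_1}/10)|z_m|$. Thus a transfer matrix over at most $m_0q\le q'$ sites has norm at least
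\[
c|P_0|\exp\big(c\sqrt{\chi_1}\,q^{-4}q'\big).
\]
By \eqref{chi} this exceeds $e^\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Let $E\in S\cap[E_0-\delta,E_0]$.

\emph{Localization in space.}
Fix a small $c_1>0$. By Lemma~\ref{barrier} and submultiplicativity, $\sup_\T\|A_n\|\ge e^{c\tau}$ for some $n\le c_1q'$. The three lines theorem and Cauchy's estimate give $\sup_\T\|A_n'\|\le Cn\sup_\T\|A_n\|$. So $\|A_n\|\ge\frac12e^{c\tau}$ on an arc of length $2/q'$.

By (F2) and a translation, some phase $\theta$ admits a solution $\psi$ with $r_0=1$ and $r_j\le2$ for all $j$. By (F4), the orbit of $\theta$ visits the above arc at a time in $[0,q')$ and at a time in $[-2q',-q')$. So \eqref{tri} gives $n_-\in[-2q',0]$ and $n_+\in[0,2q']$ with $r_{n_\pm}\le e^{-c\tau}$. Let $\phi$ be the normalized restriction of $\psi$ to $(n_-,n_+]$. Then
\begin{equation}\label{quasi}
\|(H_\theta-E)\phi\|\le e^{-c_2\tau}.
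\end{equation}

\emph{Localization in momentum.}
Put $X=(E_0+d-E)^{-1}-R_\theta$, so that $\|X\phi\|\le Ce^{-c_2\tau}$. By (F1), Lemma~\ref{pin} applies with $\mathcal P=e^{q(\gamma(E_0)+o(1))}$. Since $\gamma(E_0)\le\ell<2a$, it gives
\[
QXQ\ge\delta Q .
\]
The family $R_\theta$ is bounded and holomorphic in a fixed strip, and $TR_\theta T^{-1}=R_{\theta+\eta}$. So its Fourier coefficients $\hat R_j$ satisfy \eqref{comm}, and $\|\hat R_j\|\le Ce^{-c|j|}$.

For small $c_3>0$, let $f$ be the periodic function which equals $c_3\tau(1-\frac4\pi|k-\frac\pi2|)$ on the arc of $Q$ and vanishes elsewhere. Put $G=e^{f(K)}-1=QG$. Since $|f(k+2\pi j\eta)-f(k)|\le8c_3\sqrt\delta|j|$, identity \eqref{comm} gives
\[
[G,[G,\hat R_j]]=e^{f(K)}\hat R_jh_j(K)e^{f(K)},\qquad|h_j|\le4\sinh^2\big(4c_3\sqrt\delta|j|\big).
\]
Summing over $j$, we obtain
\begin{align*}
\delta\|G\phi\|^2\le\langle G\phi,XG\phi\rangle
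&=\operatorname{Re}\langle G^2\phi,X\phi\rangle-\tfrac12\langle\phi,[G,[G,X]]\phi\rangle\\
&\le Ce^{(2c_3-c_2)\tau}+Cc_3^2\delta\,(\|G\phi\|^2+1).
\end{align*}
If $c_3$ is small, this yields $\|G\phi\|\le1$. Hence $\|Q_0\phi\|\le2e^{-c_3\tau/2}$.

Together with \eqref{quasi}, this lets us apply Proposition~\ref{slide} with $N=4q'$ and with $c\tau$ in place of $\tau$. We get the lower bound on $\rho$. We also find that $S\cap[E_0-\delta,E_0]$ lies within $e^{-c\tau}$ of $40q'$ points, which gives the bound on its measure. \qed

\section{Proof of Theorem \ref{B}}\label{s:B}

We keep the notation of Section~\ref{s:main}.

\subsection{Moduli of continuity and density}
Given $t>t_*$, choose $a,b$ so that $t(1-a/b)>1$. Then $\tau^t/q'\to\infty$ by \eqref{par}. With $s=e^{-c\tau}$, Proposition~\ref{main} gives $\rho[E_0-s,E_0]\ge c/q'$. This proves (1) for $\N$.

Now compare $\gamma(E_0+\sqrt s)$ with $\gamma(E_0)$ using \eqref{thouless}. The spectrum to the left of $E_0$ contributes positively, and the spectrum to the right contributes $O(\sqrt s)$. Hence
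\[
\gamma(E_0+\sqrt s)-\gamma(E_0)\ge\tfrac12\rho[E_0-s,E_0]\log\tfrac1s-C\sqrt s\ge c\tau/q' .
\]
This proves (1) for $\gamma$. Part (2) holds because $e^{-c\tau}/\delta\to0$.

\subsection{Failure of the Parreau--Widom condition}
Since $\ell<\beta/3$, we can take $b>6a$. Suppose that $V=V(S)<\infty$. Let $\nu$ be the equilibrium measure of $S$; note that $\operatorname{cap}S\ge1$, because $\int\gamma\,d\rho\ge0$. We first show that, for open $X\subset\R$,
\begin{equation}\label{ent}
\nu(X)\log\frac1{|X|}\le V+C .
\end{equation}
This is a quantitative form of the classical absolute continuity of harmonic measure on Parreau--Widom sets (cf.\ \cite{SY}).

Let $S_n\supset S$ be the convex hull of $S$ with the $n$ largest gaps removed, and let $g_n\le g$ be its Green function. Its equilibrium measure $\nu_n$ has density
\[
f_n(x)=\frac1\pi\prod_j|x-x_j|\prod_i|x-e_i|^{-1/2}.
\]
Here $e_i$ are the $2n+2$ endpoints, and $x_j$ are the critical points of $g_n$, one in each gap. Since $\int\log|x-z|\,d\nu_n(x)=g_n(z)+\log\operatorname{cap}S_n$, we have
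\[
\int\log(\pi f_n)\,d\nu_n=\sum_jg_n(x_j)-\log\operatorname{cap}S_n\le V .
\]
Use $f_n\log\frac1{|X|}\le f_n\log f_n+\frac1{|X|}$ on $X$, and $f_n\log f_n\ge-1$ on the rest of $S_n$. This gives \eqref{ent} for $\nu_n$. It passes to the weak limit $\nu$.

Let $\mathbb D$ be the disc of radius $\delta$ about $E_0$. By \eqref{ent} and Proposition~\ref{main},
\[
\nu(\mathbb D)\le C/\tau=o(\sqrt\delta).
\]
In $\mathbb D$ write $g=h-\int G_{\mathbb D}(\cdot,x)\,d\nu(x)$, where $G_{\mathbb D}$ is the Green function of the disc and $h\ge g\ge0$ is harmonic. Comparison with a union of two intervals containing $S$ shows that $g(E_0+\delta/2)\ge c\sqrt\delta$. By Harnack's inequality, $h\ge c\sqrt\delta$ on $I=[E_0-\delta/2,E_0]$.

The integral of the Green potential over $I$ is at most $C\delta\nu(\mathbb D)=o(\delta^{3/2})$. So $g\ge c\sqrt\delta$ on a subset of $I$ of measure at least $\delta/4$. Almost all of this subset lies in gaps, since $g=0$ almost everywhere on $S$.

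These gaps are short. By (F3), some $H_{p/q,\theta}$ has a band which comes within $C\sqrt{|\eta|}=o(\delta)$ of $E_0$ and does not extend beyond $E_0+C\sqrt{|\eta|}$. By (F1), the derivative of its discriminant is at most $e^{q(\gamma(E_0)+o(1))}=o(1/\delta)$ within $4\delta$ of $E_0$. So the band is longer than $2\delta$. By (F3) again, each gap of $S$ meeting $I$ has length at most $C\sqrt{|\eta|}$. Therefore
\[
V\ge c\sqrt\delta\cdot\frac\delta{\sqrt{|\eta|}}\ge ce^{(b/2-3a)q}\to\infty,
\]
a contradiction. \qed

\section{Proof of Theorem \ref{A}}\label{s:A}

For a general analytic potential, $\ell$ may be infinite on the whole spectrum. We therefore construct the two barriers in a different way, near a fixed rational. In this section constants may depend on that rational.

\subsection{A well near every rational}

\begin{proposition}\label{well}
Let $v$ be non-constant, and let $p/q$ be a reduced fraction with $q\ge3$. There are an interval $I$ and $c>0$ with the following property. For every subinterval $I'\subset I$ and every irrational $\alpha$ close enough to $p/q$, some $E\in I'$ satisfies
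\begin{equation}\label{atom}
\rho[E-e^{-cq'},E+e^{-cq'}]\ge c/q' .
\end{equation}
Here $q'$ is the denominator of the convergent of $\alpha$ which follows $p/q$.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the well.}
The spectrum of a $q$-periodic Schr\"odinger operator determines its discriminant. Only finitely many $q$-periodic potentials share a discriminant \cite[Theorem 1]{Pa}. Since $v$ is non-constant, $\sigma(H_{p/q,\theta})$ depends on $\theta$.

The periodic and antiperiodic eigenvalues form analytic branches in $\theta$ (Rellich), and have multiplicity at most two. So each gap is closed either for all $\theta$ or for finitely many $\theta\in\T$. Some gap of the second kind, possibly an unbounded one, must have a non-constant edge $e(\theta)$. Replacing $v$ by $-v$ if necessary, we assume that $e(\theta)$ is the upper end of a band.

Let $E_*=\max e$, and let $[\theta_1,\theta_2]\subset\R$ be a component of $\{e=E_*\}$; it may be a point. At energy $E_*$ and frequency $p/q$, the matrix $M=A_q$ has trace $2\sigma$ on $[\theta_1,\theta_2]$, with $\sigma=\pm1$. So $(\sigma M-1)^2=0$ there. Choose a convex complex neighbourhood $\Omega$ of $[\theta_1,\theta_2]$ on which
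\begin{equation}\label{nil}
\|(\sigma M-1)^2\|\le\tfrac14\quad\text{for all $(E,\alpha)$ near $(E_*,p/q)$.}
\end{equation}

Take $\bar E$ slightly below $E_*$, and different from the finitely many values of $e$ at which the gap closes. At the phase $\theta_1$, the energy $\bar E$ is interior to the band. Moving away from $[\theta_1,\theta_2]$ in either direction, $e$ falls below $\bar E$ before we leave $\Omega$. Where this first happens, the gap is open. So there are real points $\theta_-<\theta_1$ and $\theta_+>\theta_2$ in $\Omega$ at which $\bar E$ lies in the open gap. At these phases $M$ is hyperbolic. Let $I$ be a small interval about $\bar E$.

\emph{Step 2: localization in space.}
Assume that $\eta>0$; otherwise interchange $\theta_\pm$. Let $N=q\lfloor(\theta_+-\theta_-)/\eta\rfloor\le Cq'$. Consider $H_{\alpha,\theta_-}$ on $[1,N]$ with the self-adjoint boundary conditions $\Psi(0)\parallel w_-$ and $\Psi(N)\parallel w_+$. Here $w_\pm$ are fixed real vectors off the coordinate axes. The vector $w_-$ is close to the expanding direction of the hyperbolic matrix at $\theta_-$, and $w_+$ is close to the contracting direction at $\theta_+$.

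As $\alpha\to p/q$, the box contains arbitrarily long stretches on which the potential is arbitrarily close to that of $H_{p/q,\theta_1}$. The spectrum of the latter operator contains $I$. Hence the boundary value problem has an eigenvalue $E\in I'$. Let $\psi$ be the corresponding solution, and let $\phi$ be its restriction to $[1,N]$, with $\|\phi\|=1$.

The first $cq'$ matrices $M(\theta_-+m\eta)$ are uniformly close to one hyperbolic matrix, so they preserve and expand a cone about $w_-$. The same holds at the other end for the inverses and $w_+$. Thus
\begin{equation}\label{ends}
r_0+r_N\le e^{-cq'},\qquad\|(H_{\alpha,\theta_-}-E)\phi\|\le e^{-cq'} .
\end{equation}

\emph{Step 3: localization in momentum.}
For $0\le i<q$ we have $\psi(mq+i)=X(\theta_-+m\eta)\Psi(mq)$, where $X$ is the second row of $A_i$. On sequences of this form, $\sigma T-1$ acts by
\[
(\mathcal DX)(\theta)=\sigma X(\theta+\eta)M(\theta)-X(\theta).
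\]
We have $\mathcal D^2X=X(\sigma M-1)^2+O(|\eta|)(\sup\|X\|+\sup\|X'\|)$.

Let $j=\lfloor c_1q'\rfloor$ with $c_1$ small. Take $j+1$ nested neighbourhoods of $[\theta_-,\theta_+]$ in $\Omega$, whose radii decrease by $c/j$ each time. By \eqref{nil} and Cauchy's estimate, passing from one to the next, $\mathcal D^2$ multiplies the supremum norm by at most $\frac14+Cj|\eta|\le\frac12$. Hence
\[
|((\sigma T-1)^{2j}\phi)(n)|\le C2^{-j}\qquad\text{if }[n,n+2jq]\subset[1,N].
\]
For other $n$, only values of $\phi$ within $2jq$ of the ends enter. By \eqref{ends} the expression is then at most $e^{Cj-cq'}$. For small $c_1$ we conclude that $\|(\sigma T-1)^{2j}\phi\|\le e^{-cq'}$.

On the arc of $Q_0$ we have $|\sigma e^{ik}-1|\ge2\sin\frac{3\pi}{16}>1$. So $\|Q_0\phi\|\le e^{-cq'}$, and Proposition~\ref{slide} gives \eqref{atom}. None of the constants depends on $I'$.
\end{proof}

\subsection{The generic set}
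Let $E$ be as in \eqref{atom}, and put $s=e^{-cq'}$. By \eqref{mass}, $\gamma(E+i\sqrt s)\ge\gamma(E)+c$. The left-hand side is the Poisson integral of $\gamma|_\R$. So there is a real $E'$ with
\begin{equation}\label{jump}
|E'-E|\le s^{1/4},\qquad\gamma(E')\ge\gamma(E)+c/2 .
\end{equation}
Note that $q'\to\infty$ as $\alpha\to p/q$. It follows that, for each $m$, every $p/q$ with $q\ge3$ has a neighbourhood in which all irrational $\alpha$ have these properties:
\begin{itemize}
\item[(i)] $|\N(E')-\N(E)|>m\,\omega(|E'-E|)$ for some $E\ne E'$ at distance at most $1$;
\item[(ii)] $|\gamma(E')-\gamma(E)|>m\,\widetilde\omega(|E'-E|)$ for some such pair;
\item[(iii)] if $\gamma$ vanishes on $S(\alpha)$, then $V(S(\alpha))>m$.
\end{itemize}
Indeed, (i) follows from \eqref{atom}, and (ii) from \eqref{jump}. In (iii) we have $\gamma=g$. Apply Proposition~\ref{well} to $n$ disjoint closed subintervals of $I$. Next to each we find a point of $S(\alpha)$ and a point where $g\ge c/2$. So at least $n/2-1$ bounded gaps contribute $c/2$ each, and $n$ is arbitrary.

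For each $m$ the union of these neighbourhoods is open and dense. Intersect these sets over $m$, and with the dense $G_\delta$ set of irrationals having $\beta=\infty$. On the resulting set, (1) and (2) hold. Assertion (3) holds if $\gamma$ vanishes on $S(\alpha)$, by (iii). It also holds if $\gamma>0$ at some gap edge, by Theorem~\ref{B}(3).

It remains to discard the set $Z$ of irrational $\alpha$ for which $\gamma$ is positive somewhere on $S(\alpha)$ but vanishes at all gap edges. We show that $Z$ is nowhere dense. We use a theorem of Goldstein and Schlag \cite[Theorem 1.1]{GS2}: if $\gamma>0$ for all $(\alpha,E)$ in a product $U\times J$ of open intervals, then $S(\alpha)\cap J$ is nowhere dense for almost every $\alpha\in U$.

Let $\alpha_0\in Z$. By (F1) and (F3), there is such a product, with $U\ni\alpha_0$ arbitrarily small and $S(\alpha)\cap J\ne\varnothing$ for $\alpha\in U$. So some irrational $\alpha_1\in U$ has a gap edge in $J$. By (F3), so do all frequencies near $\alpha_1$, and these are not in $Z$. \qed

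\section{Proof of Theorem \ref{C}}\label{s:C}

We bound the oscillation of $\gamma$ by finding uniform hyperbolicity at a small height. Suppose that the cocycle is uniformly hyperbolic at a small height $y$ for all complex $E'$ with $|E'-E|<s$. Then $\gamma(\cdot,y)$ is bounded and harmonic in this disc. Also $\gamma(E',\cdot)$ is bounded and convex, hence Lipschitz. So for $|E'-E|\le s/2$,
\begin{equation}\label{osc}
|\gamma(E')-\gamma(E)|+|\gamma(E',y)-\gamma(E)|\le C|y|+C|E'-E|/s .
\end{equation}
Fix $a$ with $(t-1)\beta/t<a<L/(2\kappa)$. In this section $q$ is \emph{any} large denominator, and constants do not depend on it.

\subsection{A criterion for uniform hyperbolicity}
The next lemma is a finite-scale version of Yoccoz's criterion \cite{Yo}.

\begin{lemma}\label{yoc}
For $\eps>0$ there is $C_1$ with the following property. Let $n$ be large, and suppose that $\|A_k\|\ge e^{\eps k}$ on a horizontal line for $n\le k\le2C_1n$. Then the cocycle is uniformly hyperbolic on this line, and $\|A_k\|\ge\exp(ck/n-Cn)$ there for all $k$.
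\end{lemma}

\begin{proof}
Let $\|A\|\le e^{C_0}$, take an integer $C_1>3C_0/\eps$, and put $N=C_1n$. Suppose that a solution has $r_0=1$ and $r_j\le2$ for $|j|\le N$. Put $r=e^{-C_0n}$. If $r_j>r$ on $[0,N]$, then \eqref{tri} gives $\|A_N\|\le CNr^{-2}<e^{\eps N}$, which is impossible.

So there is a first $j_+\in[n,N]$ with $r_{j_+}\le r$. Likewise, going to the left, there is a first such $j_-\in[-N,-n]$. Between them $r_j\ge e^{-C_0}r$. By \eqref{tri}, the transfer matrix from $j_-$ to $j_+$ has norm at most $CN$. This is again impossible.

Thus, from any site, any non-zero solution doubles within $N$ steps in one of the two directions. In particular it is unbounded, and (F2) gives uniform hyperbolicity.

Given $k$, choose a solution with $r_0=1\le r_{\lfloor k/2\rfloor}$. Starting at the midpoint, jump repeatedly to sites where the norm has doubled, until we are within $N$ of $0$ or of $k$. This takes at least $k/(2N)-2$ jumps. Hence $\|A_k\|\ge\max(r_0,r_k)\ge e^{-C_0N}2^{k/(2N)-2}$.
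\end{proof}

\subsection{The scale $q$}

\begin{lemma}\label{first}
There are a real neighbourhood $U$ of $E_0$ and $C_2>0$ with the following property. For $E\in U$ and large $q$, there is $y\in[e^{-aq},2e^{-aq}]$ such that, whenever $|E'-E|\le e^{-C_2q}$, the cocycle is uniformly hyperbolic at height $y$ and
\[
\|A_k^{E'}(x+iy)\|\ge\exp(ck/q-Cq)\qquad(x\in\T,\ k\ge0).
\]
\end{lemma}

\begin{proof}
Fix a small $\eps>0$, and $h\le\eps$ with $\gamma(E_0,h)=L+2\pi\kappa h$. Put $L_1=L+(2\pi\kappa+\eps)h$. By (F1), for $E$ in a small neighbourhood $U$ and large $n$,
\[
\gamma(E)\ge L-\eps h,\qquad\|A_n(z)\|\le e^{nL_1}\quad(|\im z|\le h).
\]
Averaging over unit vectors $w,w'$ shows that some $f_n=\langle w,A_nw'\rangle$ has $\int_\T\log|f_n|\ge n\gamma(E)-C$. Let $z_i$ be its zeros in the cylinder $|\im z|<h$, and let $G$ be the Green function of this cylinder. Then
\[
nL_1-\log|f_n(z)|=u(z)+\sum_iG(z,z_i),
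\]
with $u\ge0$ harmonic. Since $\int_\T G(x,z_i)\,dx=\pi(h-|\im z_i|)$, we get
\begin{equation}\label{jen}
\int_\T u+\pi\sum_i(h-|\im z_i|)\le(2\pi\kappa+3\eps)hn .
\end{equation}
Call $z_i$ \emph{near} if $|\im z_i|\le\eps h$. By \eqref{jen}, there are at most $(2\kappa+C\eps)n$ near zeros.

Let $m$ be a large fixed integer. The functions $f_n$ with $mq\le n\le2C_1mq$ have $O(q^2)$ near zeros in total. Choose $y\in[e^{-aq},2e^{-aq}]$ at distance at least $q^{-3}e^{-aq}$ from their imaginary parts.

Fix $z$ with $\im z=y$, and average over the points $z+j\alpha$, $0\le j<q$. These points equidistribute on $\T$ as $q\to\infty$, uniformly in $z$. Positive harmonic functions on $|\im z|<\eps h$ with mean $1$ on $\T$ form a compact family. So for large $q$, the averages of $u$, and of $G(\cdot,z_i)$ for zeros which are not near, are at most twice their means on $\T$.

For a near zero, the orbit point closest to it contributes at most $a+o(1)$. The other points contribute at most the mean plus $o(1)$, since the orbit is $\frac1{2q}$-separated and the singularity is logarithmic. With \eqref{jen}, this gives
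\[
\frac1q\sum_{j<q}\log|f_n(z+j\alpha)|\ge n(L-2\kappa a-C\eps)\ge3\eps n
\]
for small $\eps$; here $C$ does not depend on $\eps$.

Since $\|A_n(z)\|\ge e^{-Cq}\|A_n(z+j\alpha)\|$, we obtain $\|A_n(z)\|\ge e^{2\eps n}$ if $m$ is large. The lower bound $e^{\eps n}$ survives a change of energy by $e^{-C_2q}$. Now apply Lemma~\ref{yoc}.
\end{proof}

\subsection{The scale $q'$}

\begin{lemma}\label{second}
Suppose also that $q'\ge q^{20}$, and put $B=q'e^{-aq}+q^8$. For $E\in U$ there is $y'\in[0,Ce^{-q^2}]$ such that the cocycle is uniformly hyperbolic at height $y'$ whenever $|E'-E|\le e^{-Cq^2B}$.
\end{lemma}

\begin{proof}
Recall that $q'\le e^{Cq}$, since $\beta<\infty$. We first work at the height $y$ and the energies $E'$ of Lemma~\ref{first}. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm, and put
\[
X_k(z)=A_k(z-k\alpha),\qquad\varphi_k(z)=\log\frac{\|A(z+\alpha)X_k(z)\|_2}{\|X_k(z)\|_2}.
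\]
Since $X_{k+1}(z)=X_k(z)A(z-k\alpha)$, the singular value decomposition shows that $X_kX_k^*/\|X_k\|_2^2$ changes by $O(\|X_k\|^{-2})$ from $k$ to $k+1$. The same is then true of $\varphi_k$. With $k_1=q^4$, Lemma~\ref{first} gives $|\varphi_k-\varphi_{k_1}|\le e^{-q^2}$ for $k\ge k_1$. By telescoping,
\[
\log\|A_n(z)\|=\sum_{k<n}\varphi_{k_1}(z+k\alpha)+O(k_1+ne^{-q^2}).
\]
In particular, the mean of $\varphi_{k_1}$ is $\gamma(E',y)+O(e^{-q^2})$.

The function $x\mapsto\|A_k(x+iy)\|_2^2$ is at least $2$ on $\T$. It extends holomorphically to a fixed strip, with bound $e^{Ck}$. So it has $O(k)$ zeros in a smaller strip, each at distance at least $e^{-Ck}$ from $\T$. Factoring them out shows that its logarithm has variation $O(k^2)$. Thus $\operatorname{Var}\varphi_{k_1}\le Cq^8$, and (F4) gives
\[
\log\|A^{E'}_{2q'}(x+iy)\|=2q'\gamma(E',y)+O(q^8).
\]

Put $\Phi(z,E')=e^{-2q'\gamma(E)}A^{E'}_{2q'}(z)$ for $|E'-E|\le e^{-C_2q}/q'$. By \eqref{osc},
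\[
e^{-CB}\le\|\Phi(x+iy,E')\|\le e^{CB}\qquad(x\in\T).
\]
By complex conjugation the same holds at height $-y$. The maximum principle and the three lines theorem extend the upper bound to $|\im z|\le20y$.

We use Cartan's estimate \cite[Lecture 11]{Le} in the following form. Let $f$ be holomorphic in a disc of radius $6r$, with $|f|\le e^{B'}$, and with $|f|\ge e^{-B'}$ at the centre. For $\Lambda\ge1$, we have $|f|\ge e^{-C\Lambda B'}$ in the concentric disc of radius $r$, outside discs whose radii sum to at most $re^{-\Lambda}$.

Cover the cylinder $0\le\im z\le y$ by $O(1/y)$ discs of radius $3y$ centred at height $y$. In each, apply Cartan's estimate with $\Lambda=q^2$ to the entry of $\Phi(\cdot,E)$ which is largest at the centre. The radii of all the exceptional discs sum to $O(e^{-q^2})$. So for some $y'\in[0,Ce^{-q^2}]$,
\[
\|\Phi(x+iy',E)\|\ge e^{-Cq^2B}\qquad(x\in\T).
\]
By Cauchy's estimate in $E'$, half of this bound persists for $|E'-E|\le e^{-C'q^2B}$.

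Since $q^2B=o(q')$, on this line we have $\|A_{2q'}\|\ge e^{3q'L/2}$, while $\|A_{q'}\|\le e^{5q'L/4}$ by (F1). If some solution had $r_j\le2r_0$ for all $j$, then multiplying in an orthonormal basis containing $\Psi(0)/r_0$ would give
\[
\|A_{2n}(z-n\alpha)\|\le2\|A_n(z)\|+2\|A_n(z-n\alpha)\| .
\]
This fails for $n=q'$. So there is no non-zero bounded solution, and (F2) applies.
\end{proof}

\subsection{Conclusion}
For large $\tau$, let $O_\tau$ be the supremum of $|\gamma(E')-\gamma(E)|$ over $E\in U$ and complex $E'$ with $|E'-E|\le e^{-2\tau}$. We claim that
\begin{equation}\label{final}
O_\tau\le C\tau^{1-t}.
\end{equation}
Choose consecutive denominators with $C_2q\le\tau<C_2q'$. Lemma~\ref{first} and \eqref{osc} give $O_\tau\le Ce^{-aq}+Ce^{-\tau}$. This is enough if $\tau^{t-1}\le e^{aq}$.

Otherwise $\tau>e^{aq/(t-1)}$, and in particular $q'\ge q^{20}$. Our choice of $a$ means that $\beta-a<a/(t-1)$. Since $B\le e^{(\beta-a+o(1))q}+q^8$, we get $q^2B=o(\tau)$. Lemma~\ref{second} and \eqref{osc} then give $O_\tau\le Ce^{-q^2}+Ce^{-\tau}$. This is enough, because $\tau\le e^{Cq}$.

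Estimate \eqref{final} shows that $\gamma\in\uc[\omega_{t-1}]$ on $U$. Together with \eqref{mass}, it shows that $\N\in\uc[\omega_t]$ on $U$. \qed

\begin{proof}[Proof of Corollary \ref{amo}]
The negative statements follow from Theorem~\ref{B} at any gap edge. If $t_*=1$, the positive statements reduce to the Craig--Simon theorem. Otherwise $\lambda\ne1$ and $\beta<\infty$. For $\lambda>1$ they follow from Theorem~\ref{C} and compactness, since $L=\log\lambda$ and $\kappa=1$ on the spectrum. For $\lambda<1$, use Aubry duality: $\N_\lambda(E)=\N_{1/\lambda}(E/\lambda)$ and $\gamma_\lambda(E)=\gamma_{1/\lambda}(E/\lambda)+\log\lambda$.
\end{proof}

\end{document}
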